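\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FN}{\mathbb{F}_n}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Pos}{\mathfrak{A}}
\newcommand{\Stab}{\mathrm{Stab}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The mapping torus group of a free group automorphism is CAT(0) if and only if it carries a Euclidean structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which mapping torus groups $\FN\rtimes_\alpha\Z$ are CAT(0). Such a group is CAT(0) if and only if its abelian subgroups carry inner products that are compatible with conjugation and with centralizers. Thus the obstruction found by Gersten in 1994 is the only one. The condition need only be checked on the canonical subgroups of polynomial growth. The proof includes a CAT(0) combination theorem for relatively hyperbolic groups with virtually special Dehn fillings. As an application, $\FN\rtimes_\alpha\Z$ is CAT(0) as soon as it virtually embeds in a CAT(0) group.
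\end{abstract}

\section{Introduction}

Let $\alpha$ be an automorphism of a free group $\FN$ of finite rank, and let $G_\alpha=\FN\rtimes_\alpha\Z$ be its mapping torus group. If $\alpha$ is induced by a homeomorphism of a surface with boundary, then $G_\alpha$ is a {\em CAT(0) group}: it acts geometrically (properly, cocompactly and by isometries) on a CAT(0) space \cite{Le}. Gersten \cite{Ge} discovered that this fails for some other $\alpha$, and Bridson and Vogtmann \cite{BV} asked for a classification of the $\alpha$ for which it holds. We give such a classification.

The starting point is the theorem of Gautero and Lustig \cite{GL}. The polynomially growing conjugacy classes of $\FN$ are carried by a canonical finite family $\mathcal H(\alpha)$ of subgroups, and $G_\alpha$ is strongly hyperbolic relative to the family $\mathcal H_\alpha$ of their mapping tori.

\begin{theorem}\label{main}
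For every automorphism $\alpha$ of $\FN$ the following are equivalent:
\begin{enumerate}
\item[(1)] $G_\alpha$ is a CAT(0) group.
\item[(2)] $G_\alpha$ acts freely by semisimple isometries on a complete CAT(0) space.
\item[(3)] $G_\alpha$ carries a Euclidean structure.
\item[(4)] Every group in $\mathcal H_\alpha$ carries a Euclidean structure.
\item[(5)] Every group in $\mathcal H_\alpha$ is a CAT(0) group.
\end{enumerate}
\end{theorem}

Here a {\em form} on a group $G$ assigns a real number $\chi(g,g')$ to every pair of commuting elements, in such a way that $\chi$ is symmetric, is invariant under simultaneous conjugation, and $\chi(g,\cdot)$ is a homomorphism on the centralizer of $g$. A {\em Euclidean structure} is a form with $\chi(g,g)>0$ for all $g\ne1$.

For instance, in Gersten's group an element $t$ commutes with an element $a\ne1$ and is conjugate to $at$ and to $a^2t$. The three equal values $\chi(a^kt,a^kt)$, $k=0,1,2$, force $\chi(a,a)=0$. Theorem \ref{main} says that a computation of this kind is responsible whenever $G_\alpha$ is not CAT(0). Since condition (2) passes to subgroups and to torsion-free finite extensions, we obtain:

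\begin{corollary}\label{cor}
If a finite index subgroup of $G_\alpha$ embeds in a CAT(0) group, then $G_\alpha$ is CAT(0). In particular:
\begin{enumerate}
\item[(a)] for $k\neq0$, the group $G_\alpha$ is CAT(0) if and only if $G_{\alpha^k}$ is;
\item[(b)] $G_\alpha$ is CAT(0) if it virtually embeds in a right-angled Artin group;
\item[(c)] $G_\alpha$ is CAT(0) if a power of $\alpha$ induces an inner automorphism on each member of $\mathcal H(\alpha)$.
\end{enumerate}
\end{corollary}

The implication (5)$\Rightarrow$(1) is a case of a general result. The term {\em special fillings} is explained in Definition \ref{sf}.

\begin{theorem}\label{comb}
Let $G$ be hyperbolic relative to one-ended subgroups $P_1,\ldots,P_s$, and suppose that $G$ has special fillings. If every $P_i$ is a CAT(0) group, then so is $G$.
\end{theorem}

Several cases of Theorem \ref{main} were known. Brady \cite{Br} settled rank $2$, and Hagen and Wise \cite{HW} cubulated all hyperbolic $G_\alpha$. Further families were treated by Samuelson \cite{Sa}, Lyman \cite{Ly}, Wu and Ye \cite{WY}, and most recently by Delage \cite{De}, who also corrects a statement of \cite{Sa}. The necessity of (3) is classical: it underlies \cite{Ge} and the work of Kapovich and Leeb \cite{KL}. Dahmani and Krishna \cite{DK} constructed relative cubulations for relatively irreducible, relatively atoroidal automorphisms. These actions are not proper.

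\smallskip

The proof has two independent halves. In \S\ref{walls} we cubulate $G$ relative to the $P_i$, using the criterion of Einstein and Groves \cite{EG1}. In \S\ref{blowup} we replace the fixed sets of the $P_i$ by CAT(0) spaces. The difficulty is that the geometry of $P_i$ must be continued along the hyperplanes, where only compact fibres are available. We solve it by warping a $P_i$-space so that it is locally isometric to a compact cone. Such cones are familiar from CAT(0) Dehn filling \cite{FM}, and our ordering of the hyperplanes is inspired by \cite{Ag}.

The second half (\S\ref{tame} and \S\ref{lengths}) treats polynomial growth. These groups split repeatedly over cyclic subgroups, and one can glue CAT(0) spaces along such a splitting if the translation lengths match. The heart of the matter is that finitely many translation lengths can be prescribed, subject only to a Euclidean structure. This yields:

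\begin{proposition}\label{poly}
The mapping torus of a polynomially growing automorphism of a finitely generated free group is CAT(0) if it carries a Euclidean structure.
\end{proposition}

\section{Relative hyperbolicity and Dehn fillings}

We use \cite{BHa} for CAT(0) geometry and \cite{Hr} for relative quasiconvexity. A subset of a group is {\em closed} if it is closed in the profinite topology. A $G$-set is {\em cofinite} if it has finitely many orbits.

Let $G$ be hyperbolic relative to $P_1,\ldots,P_s$, and let $\XX$ be the cusped space of \cite{GM1}. This graph is obtained from a Cayley graph by attaching horoballs. The {\em depth} of a vertex is its distance from the Cayley graph, and the part of a horoball beyond any large depth is convex.

A {\em filling} is a quotient $q:G\to\bar G=G/N$, where $N$ is the normal closure of subgroups $N_i\lhd P_i$. A statement holds for {\em long} fillings if it holds whenever the $N_i$ avoid a suitable finite subset of $G\smallsetminus\{1\}$. Each horoball is stabilized by a conjugate of some $P_i$, and we call the corresponding conjugate of $N_i$ its {\em kernel}.

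\begin{theorem}[\cite{Os,GM1,AGM1}]\label{filling}
There is $\delta\ge1$ such that for every $r$, all long fillings have the following properties.
\begin{enumerate}
\item[(a)] $\bar G$ is hyperbolic relative to the $P_i/N_i$, with cusped space $\bar\XX=N\backslash\XX$. Both $\XX$ and $\bar\XX$ are $\delta$-hyperbolic.
\item[(b)] Every ball of radius $r$ in $\XX$ whose centre has depth $\le r$ maps isometrically onto a ball of $\bar\XX$.
\item[(c)] If $1\ne g\in N$, then a geodesic $[1,g]$ reaches depth $r$ in some horoball whose kernel contains an element $m$ with $d(1,mg)<d(1,g)$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{sf}
The group $G$ has {\em special fillings} if, for any finite index subgroups $P_i^0\le P_i$, there are arbitrarily long fillings with $N_i\le P_i^0$ of finite index in $P_i$ such that $\bar G$ is hyperbolic and virtually compact special.
\end{definition}

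In that case the $P_i$ are residually finite. In a virtually compact special hyperbolic group, every product of finitely many quasiconvex subgroups is closed \cite{HaW,Mi}.

A relatively quasiconvex subgroup $H$ is {\em full} if it meets each conjugate of each $P_i$ in a finite subgroup or in a subgroup of finite index. We recall two standard facts \cite{AGM1,MM}.
\begin{itemize}
\item There is $r_H$ with the following property. If a geodesic between two points of a coset $xH$ reaches depth $r_H$ in a horoball, then $xHx^{-1}$ meets the stabilizer of that horoball in an infinite group. Consequently, the cosets $xH$ with $xHx^{-1}\cap P_i$ finite have nearest point projections to $P_i$ of uniformly bounded diameter.
\item If $H$ is full, there are finite index subgroups $P_i^0\le P_i$ such that, for $N_i\le P_i^0$, each of these infinite intersections contains the kernel of the horoball. For long fillings of this kind, $q(H)$ is relatively quasiconvex.
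\end{itemize}

The argument for the next lemma is that of \cite{GM2}.

\begin{lemma}\label{products}
If $G$ has special fillings and $H_1,\ldots,H_k$ are full relatively quasiconvex subgroups, then $H_1\cdots H_k$ is closed.
\end{lemma}

\begin{proof}
Suppose $1\notin gH_1\cdots H_k$, and take a long filling as in Definition \ref{sf} and in the second fact above. It suffices to show that $N$ misses $gH_1\cdots H_k$, since the image of this set is closed in $\bar G$.

If not, choose $g'=gh_1\cdots h_k\in N$ with $d(1,g')$ minimal. Apply Theorem \ref{filling}(c) with $r$ large in terms of $g$, $k$ and the $r_{H_j}$. By thinness of polygons, one of the geodesics $[x_j,x_jh_j]$, where $x_j=gh_1\cdots h_{j-1}$, reaches depth $r_{H_j}$ in the horoball so obtained. Hence $m\in x_jH_jx_j^{-1}$, and $mg'\in N\cap gH_1\cdots H_k$. This contradicts minimality.
\end{proof}

\section{Polynomial growth subgroups}\label{polysub}

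The members $H_i$ of $\mathcal H(\alpha)$ are non-trivial and finitely generated. They form a malnormal family which $\alpha$ permutes up to conjugacy. The family $\mathcal H_\alpha$ contains one group $P_i=H_i\rtimes\Z$ for each $\alpha$-orbit, and these groups are one-ended. The relative hyperbolicity theorem of \cite{GL} has also been proved in \cite{Gh,DL}.

\begin{proposition}\label{Gsf}
$G_\alpha$ has special fillings relative to $\mathcal H_\alpha$.
\end{proposition}

\begin{proof}
Choose characteristic finite index subgroups $H_i^0\le H_i\cap P_i^0$ avoiding a large finite set, and let $N^1\le\FN$ be their normal closure in $G_\alpha$. Then $G_\alpha/N^1$ is hyperbolic relative to the virtually cyclic groups $P_i/H_i^0$, so it is hyperbolic. Also $\FN/N^1$ is a long filling of $\FN$ along $\mathcal H(\alpha)$ with finite peripheral quotients, so it is hyperbolic too.

Dahmani, Krishna and Mutanguha \cite{DKM} proved that a hyperbolic group of the form (hyperbolic)$\,\rtimes\,\Z$ is cocompactly cubulated. Hence $G_\alpha/N^1$ is virtually compact special \cite{Ag}. By the malnormal special quotient theorem \cite{Wi,AGM2}, filling it along any sufficiently deep finite index normal subgroups of the $P_i/H_i^0$ gives a virtually compact special hyperbolic group. The composite filling is as required.
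\end{proof}

A {\em polynomial torus} is a group $P=H\rtimes_\beta\Z$, where $H$ is free of finite rank and $\beta$ grows polynomially. Its {\em rank} is the rank of $H$. The projection $h:P\to\Z$ is the {\em height}, and elements of non-zero height are {\em vertical}.

\begin{lemma}\label{tree}
A polynomial torus $P$ of positive rank acts cocompactly and without inversions on a tree $T$ such that $H$ acts freely on the edges. Every edge stabilizer $P_e$ is generated by a vertical element, and every vertex stabilizer $P_x$ is a polynomial torus of smaller rank.
\end{lemma}

\begin{proof}
A relative train track map for $\beta$ \cite{BH} has no exponential stratum. So it permutes the edges of the top stratum, up to paths in the lower strata. Collapse the components of the lower strata in the universal covering. The map induces an isometry of the resulting tree $T$, which extends the action of $H$ to $P$. Vertex stabilizers in $H$ are proper free factors. All stabilizers in $P$ contain vertical elements, since $H\backslash T$ is finite. Subdivide to remove inversions.
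\end{proof}

We fix such a tree for every polynomial torus. Call $P$ {\em neat} if it is residually torsion-free nilpotent. Some power $\beta^k$ is unipotent on $H_1(H)$. Then all the groups $(H/\gamma_jH)\rtimes_{\beta^k}\Z$ are torsion-free nilpotent, so $P$ has a neat subgroup of finite index.

In a neat group roots are unique, so two elements commute as soon as non-trivial powers of them do. In particular, virtually abelian subgroups are abelian. They have rank at most $2$. Every non-trivial element lies in a unique maximal cyclic subgroup.

\begin{lemma}\label{neat}
Let $P$ be neat.
\begin{enumerate}
\item[(a)] If $a,b$ are vertical, every double coset $\langle a\rangle g\langle b\rangle$ is closed.
\item[(b)] If the axes in $T$ of two hyperbolic elements are distinct, their overlap has length at most the sum of the two translation lengths.
\item[(c)] The stabilizer $A_\lambda$ of an axis $\lambda$ is $\Z$ or $\Z^2$, and acts on $\lambda$ by translations. If $A_\lambda\cong\Z^2$, then a vertical element fixes $\lambda$ pointwise. If $A_\lambda\cong\Z$, then every long enough segment of $\lambda$ contains consecutive edges $e,e'$ with $P_e\cap P_{e'}=1$.
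\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may take $g=1$. Let $x\notin\langle a\rangle\langle b\rangle$. Products of two subgroups of a polycyclic group are closed \cite{LW}. So it suffices to keep $x$ outside this product in a torsion-free nilpotent quotient through which $h$ factors.

If $\langle a,b\rangle$ is cyclic, at most one of its elements has the height of $x$, and we separate $x$ from that element. Otherwise, take a quotient in which $a^{h(b)}\ne b^{h(a)}$. There $\langle a\rangle\cap\langle b\rangle=1$, so $x=a^kb^l$ has at most one solution $(k,l)$. A larger quotient excludes this solution.

(b) If the overlap is longer, the commutator of the two elements (or of one with the inverse of the other) fixes an edge. It lies in $H$, so it is trivial, and the axes agree.

(c) The pointwise stabilizer of $\lambda$ injects under $h$, so it is central in $A_\lambda$. Thus $A_\lambda$ is virtually abelian, hence abelian. This gives the first two assertions.

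Let $u$ translate along $\lambda$. Suppose that consecutive edge stabilizers intersect non-trivially all the way from $e$ to $ue$. Then $P_e$ and $uP_eu^{-1}$ are commensurable. Comparing heights, $u$ commutes with a non-trivial element of $P_e$, which therefore fixes $\lambda$. So $A_\lambda\cong\Z^2$.
\end{proof}

In a CAT(0) space, a point in the minimal set of an isometry $a$ has a coordinate along the axes of $a$. The next lemma provides an algebraic substitute for these coordinates.

\begin{lemma}\label{positions}
Let $\chi$ be a form on a neat polynomial torus $P$. There is a non-empty $P$-set $\Pos$, together with real numbers $(p-p')(a)$ for $p,p'\in\Pos$ and $a\in P$, such that:
\begin{enumerate}
\item[(i)] $(p-p')+(p'-p'')=(p-p'')$, each $p-p'$ is additive on abelian subgroups, and $(gp-gp')(gag^{-1})=(p-p')(a)$;
\item[(ii)] $(gp-p)(a)=\chi(g,a)$ whenever $g$ commutes with $a$;
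\item[(iii)] if $\langle a\rangle\cap\langle b\rangle=1$, then for any $p,p'$ there is $p''$ with $(p''-p)(a)=(p''-p')(b)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the bipartite graph whose vertices are the maximal cyclic subgroups and the maximal abelian subgroups of rank $2$, with edges given by inclusion.

We show by induction on the rank that $\mathcal N$ is a forest. Let $S_1,A_1,\ldots,S_k,A_k$ be an embedded cycle, with the $S_j$ cyclic. Each $S_j$ has non-abelian centralizer, so it is elliptic in $T$ by Lemma \ref{neat}(c). Hence $A_j$ fixes a vertex $x_j$, and $S_j$ fixes $[x_{j-1},x_j]$. By induction the $x_j$ are not all equal. So two of these segments share an edge. The corresponding $S_j$ then lie in one cyclic group and coincide, a contradiction.

The normalizer of a vertex $S$ of $\mathcal N$ centralizes $S$. This is clear if $S$ is cyclic. If $S$ has rank $2$, its normalizer meets $H$ in a cyclic group, so it is virtually abelian and equals $S$.

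For one $S$ in each orbit, let $g$ in the normalizer act on $\Pos_S=\mathrm{Hom}(S,\R)$ by adding $\chi(g,\cdot)$. Transport these affine spaces by $P$. For one edge $S\subset A$ in each orbit, choose an affine map $\Pos_A\to\Pos_S$ whose linear part is restriction. It is equivariant under the edge stabilizer $A$, so it can be transported as well.

Let $\Pos$ be the set of families of points $p_S\in\Pos_S$ compatible with these maps. Properties (i) and (ii) are clear. The maps are onto and $\mathcal N$ is a forest, so every compatible family on a subtree extends to an element of $\Pos$. Thus $\Pos\neq\emptyset$. Property (iii) follows because distinct maximal cyclic subgroups of a rank $2$ vertex are linearly independent.
\end{proof}

\section{Walls in relatively hyperbolic groups}\label{walls}

Given a function $f$ with values in $\{0,1\}$ on the vertices of a graph, its {\em frontier} is the set of edges on which $f$ is not constant.

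\begin{lemma}\label{colouring}
Let a virtually compact special hyperbolic group $\Gamma$ act geometrically on a graph. Let $S_0,S_1$ be disjoint sets of vertices with disjoint limit sets. Then there are a quasiconvex subgroup $H$ and an $H$-invariant function $f$, with $H$-cofinite frontier, such that $f=\epsilon$ on $S_\epsilon$ for $\epsilon=0,1$.
\end{lemma}

\begin{proof}
After passing to a finite index subgroup, we can map the graph by an equivariant quasi-isometry to the vertices of a CAT(0) cube complex on which $\Gamma$ acts geometrically.

Let $D$ be a large compact convex subcomplex. Its complement is covered by the finitely many half-spaces that are disjoint from $D$ and adjacent to it. Such a half-space, or its hyperplane, has {\em type} $\epsilon$ if the limit set of the half-space meets that of $S_\epsilon$. For large $D$ all these half-spaces have small visual diameter, so half-spaces of different types are disjoint. Those of type $\epsilon$ contain all vertices in a neighbourhood of the limit set of $S_\epsilon$.

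Hyperplane stabilizers and their double cosets are closed. So there is a finite index subgroup $\Gamma'$ with two properties: no $\Gamma'$-translate of a hyperplane of either type crosses $D$, and translates of hyperplanes of different types are distinct and do not cross.

Cut along all these translates, and let $Y$ be the convex subcomplex given by the piece containing $D$. Its stabilizer $H$ in $\Gamma'$ acts cocompactly on $Y$, so it is quasiconvex. Its limit set misses those of $S_0$ and $S_1$.

Put $f=1$ on the vertices separated from $Y$ by a translate of type $1$ adjacent to $Y$, and $f=0$ elsewhere. Two half-spaces that are disjoint from $Y$ and adjacent to it can meet only if their hyperplanes cross or coincide. Hence every frontier edge has a vertex in $Y$, and $f=\epsilon$ on the original half-spaces of type $\epsilon$.

Pull $f$ back to the graph. It has the required values outside a finite subset $S'$ of $S_0\cup S_1$. Only finitely many elements of $H$ send a point of $S'$ into $S_0\cup S_1$. Pass to a finite index subgroup of $H$ avoiding the non-trivial ones, and correct $f$ on the orbits of $S'$.
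\end{proof}

An action of $G$ on a CAT(0) cube complex is {\em relatively geometric} if it is cocompact, each $P_i$ fixes a point, and each infinite cube stabilizer has finite index in a conjugate of some $P_i$. Hyperplane stabilizers are then full and relatively quasiconvex \cite{EG2}.

\begin{proposition}\label{cubulation}
If the $P_i$ are one-ended and $G$ has special fillings, then $G$ has a relatively geometric action on a CAT(0) cube complex.
\end{proposition}

\begin{proof}
By the criterion of \cite{EG1}, it suffices to prove the following. For any $\xi_0\ne\xi_1$ in $\partial\XX$ there is a full relatively quasiconvex subgroup $H$ of codimension one, with limit set $\Lambda H$, such that $\xi_0,\xi_1$ lie in components of $\partial\XX\smallsetminus\Lambda H$ that are in different $H$-orbits.

Let $\gamma$ be a geodesic from $\xi_0$ to $\xi_1$, with $\gamma(0)$ of depth $0$. Put $\kappa=100\delta$, choose $\ell\gg\kappa$ and $R\gg\ell$ depending only on $\delta$, and put $r=3R$. Take a filling as in Definition \ref{sf} which satisfies Theorem \ref{filling} for the radius $10r$. Let $o,a_0,a_1\in\bar\XX$ be the images of $\gamma(0),\gamma(-R),\gamma(R)$.

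\smallskip
\noindent{\em Step 1: a wall in $\bar\XX$.}
Truncate $\bar\XX$ at a depth $d>r$ at which the levels of all horoballs have diameter $\le1$. The group $\bar G$ acts geometrically on the truncated graph, which is isometrically embedded. Apply Lemma \ref{colouring} to this graph and to the sets defined by the Gromov products
$$S_\epsilon=\{x\mid (x\,|\,a_\epsilon)_o\ge R/8\}.$$
We obtain a subgroup $\bar H$ and a function $f$.

Let $\bar W_0$ be the union of all geodesics of the truncated graph between vertices of frontier edges. Whenever $\bar W_0$ reaches depth $r$ in a horoball, add all points of depth $\ge r$ of that horoball. The resulting set $\bar W_1$ is $\kappa$-quasiconvex. Extend $f$ beyond depth $d$ by the value $0$ in these horoballs, and by its constant value on level $d$ in the others. Then the whole frontier lies in $\bar W_1$.

Let $\bar W$ be the $\kappa$-neighbourhood of $\bar W_1$. Its part of depth $\le d'$ is $\bar H$-cofinite for every $d'$. Any two of its vertices $x,y$ are joined within $\bar W$ by a path of length at most $d(x,y)+4\kappa$. Vertices $x$ of frontier edges in the truncated graph satisfy $(x\,|\,a_\epsilon)_o\le R/8+1$ for both $\epsilon$. By thinness of triangles it follows that $d(a_\epsilon,\bar W)\ge R/2$.

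\smallskip
\noindent{\em Step 2: lifting the wall.}
The image of $\gamma[-R,R]$ is a geodesic containing frontier edges, and they all lie on a subsegment contained in $\bar W$. Let $W$ be the component of the preimage of $\bar W$ that contains the corresponding subsegment of $\gamma$. Let $H$ be its stabilizer in $q^{-1}(\bar H)$. The part of $W$ of any bounded depth is $H$-cofinite.

Suppose $x,y\in W$ are joined in $W$ by a path of length $\le\ell$. If $x$ has depth $>2r$, then $W$ contains the whole part of depth $\ge r$ of that horoball, and hence a geodesic $[x,y]$. Otherwise Theorem \ref{filling}(b) gives a path in $W$ from $x$ to $y$ of length at most $d(x,y)+4\kappa$. So geodesics of the graph $W$ are $\ell$-local $(1,4\kappa)$-quasigeodesics of $\XX$. Therefore $W$ is quasiconvex, with a constant depending only on $\delta$.

It follows that $H$ is relatively quasiconvex. If $W$ reaches depth $>2r$ in a horoball, then $H$ contains its kernel. Hence $H$ is full, and $\Lambda H$ is the limit set of $W$.

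\smallskip
\noindent{\em Step 3: the two sides.}
Consider the $1$-cochain on $\XX$ which equals the coboundary of $f\circ q$ on $W$ and vanishes elsewhere. A loop of length $\le\kappa$ that meets its support lies in $W$. So the cochain vanishes on all loops of length $\le\kappa$, and by hyperbolicity on all loops. It is thus the coboundary of a function $f_W$ which agrees with $f\circ q$ on $W$. This function is $H$-invariant, takes values in $\{0,1\}$, and has its frontier in $W$.

By quasiconvexity, $f_W$ is constant near each point of $\partial\XX\smallsetminus\Lambda H$. This partitions that set into two $H$-invariant open sets. We have $f_W(\gamma(-R))\ne f_W(\gamma(R))$, and both points are at distance $\ge R/2$ from $W$. By quasiconvexity the two remaining rays of $\gamma$ miss $W$ and diverge from it. So $\xi_0$ and $\xi_1$ lie in different sets of the partition.

Finally, every neighbourhood of $\xi_\epsilon$ contains points of $G$ arbitrarily far from $H$. The frontier of $f_W$ in the Cayley graph is $H$-cofinite, so $H$ has codimension one.
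\end{proof}

\section{Blowing up the parabolic fixed sets}\label{blowup}

Let $G$ act cocompactly on a CAT(0) cube complex $C$. A {\em fibre system} assigns to every cube $\sigma$ a proper CAT(0) space $K_\sigma$, and to every inclusion $\sigma\subset\tau$ an isometric embedding $K_\tau\to K_\sigma$, compatibly with composition. Its {\em total space} is obtained by gluing the products $\sigma\times K_\sigma$.

For a vertex $x$ of $\sigma$ we regard $K_\sigma$ as a subspace of $K_x$. The system is {\em orthogonal} if at every vertex $x$:
\begin{enumerate}
\item[(O1)] for $\dim\sigma\geq1$, the space $K_\sigma$ is the intersection of the $K_e$ over the edges $e$ of $\sigma$ at $x$;
\item[(O2)] if $e,e'$ span a square, then the nearest point projection $\pi_e:K_x\to K_e$ maps $K_{e'}$ into $K_{e'}$.
\end{enumerate}
Condition (O2) holds if $K_e$ and $K_{e'}$ are nested. A product of orthogonal systems is orthogonal.

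\begin{lemma}\label{total}
Suppose that $G$ acts on an orthogonal fibre system, and that each $\Stab(\sigma)$ acts geometrically on $K_\sigma$. Then the total space $X$ is CAT(0), and $G$ acts geometrically on it.
\end{lemma}

\begin{proof}
The subspaces $K_\tau$ with $\tau\supset\sigma$ form a locally finite family in $K_\sigma$. So $X$ is locally compact, the action is proper and cocompact, and $X$ is complete. The preimage in $X$ of the open star of any cube is contractible, so $X$ is homotopy equivalent to $C$. It remains to see that $X$ is locally CAT(0).

Locally $X$ is isometric to a space $X_S=\bigcup_\sigma[0,\infty)^\sigma\times K_\sigma$. Here $S$ is a finite set of edges at a vertex $x$, and $\sigma$ runs over the cubes at $x$ spanned by subsets of $S$. We use induction on $|S|$.

Let $e\in S$, and let $S'$ consist of the edges of $S$ that span a square with $e$. Since links are flag and (O1) holds, $X_S$ is obtained from $X_{S\smallsetminus\{e\}}$ by attaching $X'\times[0,\infty)$ along
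$$X'=\bigcup_{\sigma\subset S'}[0,\infty)^\sigma\times(K_\sigma\cap K_e).$$
By (O1) and (O2), the map $(t,y)\mapsto(t|_{S'},\pi_e y)$ is a $1$-Lipschitz retraction of $X_{S\smallsetminus\{e\}}$ onto $X'$. So $X'$ is convex, and $X_S$ is CAT(0) by \cite[II.11.1]{BHa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comb}]
Let $C$ be given by Proposition \ref{cubulation}. Fix $P=P_i$, acting geometrically on a CAT(0) space $Y$.

Let $D$ be the union of the cubes whose stabilizer has finite index in $P$. By almost malnormality, $gD\cap D=\emptyset$ for $g\notin P$, so $D$ is compact. It is the fixed set of a finite index subgroup of $P$, so it is convex. Let $L$ be the set of hyperplanes adjacent to $D$ but not crossing it. This is a cofinite $P$-set.

If $\Stab(u)\cap P$ is infinite for a hyperplane $u$, then a finite index subgroup of $P$ fixes a point of $u$, so $u$ crosses $D$. In particular, stabilizers in $P$ of elements of $L$ are finite, and there is a $P$-equivariant map $\pi:L\to Y$.

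\smallskip
\noindent{\em Step 1: ordering the hyperplanes.}
Hyperplane stabilizers are closed by Lemma \ref{products}. So there is a finite index subgroup $G'\lhd G$ such that crossing hyperplanes lie in different $G'$-orbits, and no $G'$-translate of a hyperplane crossing $D$ lies in $L$.

Call a hyperplane {\em ordinary} if it is not a $G'$-translate of one crossing $D$. Order the $G'$-orbits of ordinary hyperplanes, and let $k$ be their number. A {\em chain} is a sequence of ordinary hyperplanes in which consecutive ones cross. Descending chains have length less than $k$.

Represent each hyperplane by a coset of one of finitely many hyperplane stabilizers. Crossing hyperplanes give cosets at bounded distance, and ordinary ones give cosets with uniformly bounded projection to $P$. So there are only finitely many $P$-orbits of pairs $v,v'\in L$ joined by a chain of length $\le2k$. Rescale $Y$ so that $d(\pi v,\pi v')\le\rho:=1/100$ for all such pairs.

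Choose a finite index subgroup $P'\lhd P$, contained in $G'$, whose non-trivial elements move all points of $Y$ by at least $2\pi$. Let $\bar\pi:L\to P'\backslash Y$ be the induced map.

\smallskip
\noindent{\em Step 2: a deeper subgroup.}
We claim that there is a finite index subgroup $G''\lhd G$, with $G''\le G'$ and $G''\cap P\le P'$, such that:
\begin{quote}
$(*)$ \ If $v,v'\in L$, $g\in G''$, and $v,gv'$ are joined by a chain of length $\le2k$, then $d(\bar\pi v,\bar\pi v')\le\rho$.
\end{quote}
Let $v,v'$ range over representatives of the $P'$-orbits in $L$ with $d(\bar\pi v,\bar\pi v')>\rho$. Let $\Sigma$ be the set of $g\in G'$ for which $v$ and $gv'$ are joined by such a chain. By Step 1, $\Sigma\cap P'=\emptyset$.

The hyperplanes crossing a given hyperplane $w$ form finitely many orbits under $H_w=\Stab_{G'}(w)$. So $\Sigma$ is a finite union of sets $H_{w_0}\cdots H_{w_j}g_0$. By Lemma \ref{products}, $P'\Sigma$ is closed, and so is $P'$. Since $1\notin P'\Sigma$, we can choose $G''$ with $G''\cap P\le P'$ and $G''P'\cap\Sigma=\emptyset$ for all of the finitely many pairs. This gives $(*)$.

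\smallskip
\noindent{\em Step 3: the fibres.}
The compact space $P'\backslash Y$ is CAT(1), by \cite[II.4.16]{BHa}. So the Euclidean cone of radius $1$ over it,
$$B=[0,1]\times_t(P'\backslash Y),$$
is a compact CAT(0) space \cite[II.3.14]{BHa}. We let $G''$ act trivially on $B$. The warped product
$$Y^+=[0,1]\times_{\max(t,1/2)}Y$$
has a positive convex warping function, so it is CAT(0) \cite{AB}, and $P$ acts geometrically on it. Identify $Y$ and $P'\backslash Y$ with the levels $t=1$. The natural map $Y^+\to B$ sends each ball of radius $1/10$ centred on this level isometrically onto a ball.

Assign a point $b(u)\in B$ to each ordinary hyperplane $u$, constantly on $G''$-orbits, as follows. If $u$ is joined by a chain of length $\le k$ to some $gv$ with $g\in G''$ and $v\in L$, choose one such $v$ and put $b(u)=\bar\pi v$. Otherwise choose $b(u)$ arbitrarily. Let $K_u$ be the closed convex hull of the points $b(u')$, where $u'$ is reached from $u$ by a descending chain of length $\ge0$. If $u'$ crosses $u$ and is lower, then $K_{u'}\subset K_u$.

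For $v\in L$, property $(*)$ shows that $K_v$ lies in the $\rho$-ball about $\bar\pi v$. Lift it to the $\rho$-ball about $\pi v$ in $Y^+$. If $v,v'\in L$ cross, then $d(\pi v,\pi v')\le\rho$, so their lifts are again nested.

Now define a $G''$-equivariant fibre system:
\begin{itemize}
\item if $\sigma$ is crossed by an ordinary hyperplane, put $K_\sigma=K_u$ for the lowest such hyperplane $u$;
\item if $\sigma\subset D$, put $K_\sigma=Y^+$, and transport this to the $G''$-translates of $D$;
\item in all other cases put $K_\sigma=B$.
\end{itemize}
The embeddings are the inclusions and the lifts just described. They are well defined because an edge at a vertex of $D$ either lies in $D$ or is dual to a member of $L$, which is ordinary. The fibres of two edges spanning a square are nested, so the system is orthogonal.

\smallskip
\noindent{\em Step 4: passing to $G$.}
Do this for every $P_i$, and replace the groups $G''$ by their intersection. The product of the translates of all these systems by coset representatives of $G/G''$ is an orthogonal system on which $G$ acts. Cubes with finite stabilizer have compact fibres.

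Over $D$, the non-compact factors are copies of $Y^+$ indexed by $P/(P\cap G'')$, and they do not depend on the cube of $D$. Their product contains a $P$-invariant convex diagonal copy of $Y^+$. In this product, the fibres of the cubes that meet $D$ without lying in it form finitely many $P$-orbits of compact sets.

Replace the product by a closed neighbourhood of the diagonal that contains all these sets, and do so equivariantly. Conditions (O1) and (O2) are preserved. Every cube stabilizer now acts geometrically on its fibre, and Lemma \ref{total} applies.
\end{proof}

\section{Tame spaces}\label{tame}

In \S\ref{lengths} we construct actions on CAT(0) spaces that are not locally compact. This section shows how to extract geometric actions from them. Throughout, $P$ is a polynomial torus. A {\em flat} is a non-empty convex subspace isometric to a closed convex subset of a finite dimensional Euclidean space.

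\begin{definition}
A {\em marked space} for $P$ is a CAT(0) space $M$ with an isometric $P$-action and an equivariant family of flats $(E_i)_{i\in I}$. Here $I$ is a cofinite $P$-set with infinite cyclic stabilizers $A_i$.

Let $P$ act properly by semisimple isometries on a proper CAT(0) space $Z$. A {\em task} over $Z$ consists of
\begin{itemize}
\item an equivariant family of non-empty closed convex $A_i$-cocompact sets $Y_i\subset E_i\times Z$, and
\item a cofinite $P$-set of triples $(i,j,K)$, with $K\subset Y_i\cap Y_j$ compact.
\end{itemize}
A {\em solution} is a CAT(0) space $X$ with a geometric $P$-action, an equivariant $1$-Lipschitz map $\varphi:X\to Z$, and an equivariant family of isometric embeddings $s_i:Y_i\to X$. We require that $\varphi s_i$ is the projection to $Z$, and that $s_i=s_j$ on $K$ for each triple. The marked space is {\em tame} if every task over every $Z$ has a solution.
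\end{definition}

Tameness is unaffected by rescaling $M$. We note two further cases.
\begin{enumerate}
\item[(T1)] If $P\cong\Z$ and $M$ is a Euclidean space, then $M$ is tame. Indeed, take for $X$ a large neighbourhood of an axis in $M\times Z$.
\item[(T2)] Let $(M,(E_i))$ be tame, and let $P$ act isometrically on a Euclidean space $\E$. Then $M\times\E$, with any equivariant family of flats $E_i'\subset E_i\times\E$, is tame. Indeed, replace $Z$ by $\E\times Z$.
\end{enumerate}

\begin{proposition}\label{gluing}
Let $M$ be obtained equivariantly from CAT(0) spaces $M_x$, indexed by the vertices of $T$, by identifying a flat $E_e\subset M_x$ with a flat in $M_{x'}$ for each edge $e=[x,x']$. Let $(E_i)_{i\in I}$ make $M$ a marked space. Suppose that each $i$ is of one of two kinds:
\begin{itemize}
\item {\em elliptic}: $E_i\subset M_{x(i)}$, for an equivariantly chosen vertex $x(i)$;
\item {\em hyperbolic}: $A_i$ has an axis in $T$, and $E_i\subset E_e$ for all edges $e$ of this axis.
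\end{itemize}
Suppose that each $M_x$, marked by the $E_e$ with $x\in e$ and the $E_i$ with $x(i)=x$, is tame for $P_x$. Then $(M,(E_i))$ is tame.
\end{proposition}

\begin{proof}
Fix a task over $Z$. A {\em port} at $x$ is an edge at $x$ or an elliptic index $i$ with $x(i)=x$.

We cover each $Y_i$ by {\em charts}, each consisting of a subset and a port. An elliptic $i$ has the single chart $(Y_i,i)$. For a hyperbolic $i$, choose an edge $e$ of its axis and a compact ball $B\subset Y_i$ such that every unit ball of $Y_i$ lies in an $A_i$-translate of $B$. Its charts are the pairs $(aB,ae)$ for $a\in A_i$. We make these choices equivariantly.

Form the following {\em requirements} $(j,j',K)$, where $j,j'$ are ports:
\begin{itemize}
\item $K=B\cap B'$, for charts $(B,j)$ and $(B',j')$ of the same hyperbolic index, possibly equal;
\item $K=K_0\cap B\cap B'$, for a triple $(i,i',K_0)$ of the task and charts $(B,j)$ of $i$ and $(B',j')$ of $i'$.
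\end{itemize}
Those with $K\ne\emptyset$ form finitely many orbits, and $K\subset(E_j\cap E_{j'})\times Z$. Let $e_1,\ldots,e_l$ be the shortest path from a vertex of $j$ to a vertex of $j'$. Since $M$ is a tree of spaces, $K$ lies in each $E_{e_m}\times Z$. If $l\geq1$, replace the requirement by $(j,e_1,K),(e_1,e_2,K),\ldots,(e_l,j',K)$. Now every requirement concerns two ports at a common vertex.

For each edge $e$, let $Y_e$ be a closed neighbourhood of an axis of $P_e$ in the proper space $E_e\times Z$. Choose the $Y_e$ equivariantly, and so large that $Y_e$ contains the sets $K$ of all requirements involving $e$. At each vertex $x$ we now have a task for $P_x$. Choose solutions $X_x$ equivariantly, and glue them along the copies of the $Y_e$.

The result is a CAT(0) space $X$, with an equivariant $1$-Lipschitz map $\varphi:X\to Z$. It is covered by the translates of a compact set. Since $P$ acts properly on $Z$, the preimage under $\varphi$ of a bounded set meets only finitely many of these translates. Hence $X$ is proper and the action is geometric.

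The maps $s_j$ defined on the charts of an index $i$ agree on overlaps. They define a map $s_i:Y_i\to X$ which is locally isometric. It is an isometric embedding, because local geodesics in $X$ are geodesics. The second group of requirements gives $s_i=s_{i'}$ on $K_0$.
\end{proof}

\begin{corollary}\label{proper}
A polynomial torus that acts properly by semisimple isometries on a proper CAT(0) space is a CAT(0) group.
\end{corollary}

\begin{proof}
By (T1), Proposition \ref{gluing} and induction on the rank, a single point is tame for any index set $I$. Solve the task with $I=\emptyset$.
\end{proof}

\section{Prescribing translation lengths}\label{lengths}

Let $\chi$ be a form with rational values on a neat polynomial torus, and let $\Pos$ be as in Lemma \ref{positions}. We let $P$ range over this group and its iterated vertex stabilizers, keeping $\chi$, $\Pos$ and the height fixed.

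\begin{definition}
A {\em system} for $P$ consists of:
\begin{itemize}
\item a free cofinite $P$-set $\Omega$, with an equivariant map $\Omega\to\Pos$, $v\mapsto p_v$;
\item a non-empty cofinite $P$-set $I$ whose stabilizers $A_i$ are generated by vertical elements;
\item an equivariant family of non-empty $A_i$-cofinite subsets $V_i\subset\Omega$.
\end{itemize}
A {\em realization} is a tame marked space $(M,(E_i)_{i\in I})$ with an equivariant map $\Omega\to M$, $v\mapsto y_v$, such that $E_i$ is the closed convex hull of $\{y_v\mid v\in V_i\}$. We require that some non-trivial $a\in A_i$ acts on $E_i$ as the translation by a vector $\tau(a)$, with
\begin{equation}\label{bus}
\langle y_v-y_w,\tau(a)\rangle=(p_v-p_w)(a)\qquad\text{for all }v,w\in V_i.
\end{equation}
\end{definition}

Taking $v=aw$ shows that $|\tau(a)|^2=\chi(a,a)$. Condition (\ref{bus}) passes to powers of $a$.

\begin{proposition}\label{realize}
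There is a finite set $\mathcal A(P,I)$ of abelian subgroups, independent of $\chi$, with the following property. If $\chi$ is positive definite on each of them, then every system for $P$ with index set $I$ has a realization.
\end{proposition}

\begin{proof}
We use induction on the rank. If $P=\langle a\rangle$, put $\mathcal A(P,I)=\{P\}$. Let $a$ act on $M=\R$ by the translation $\sqrt{\chi(a,a)}$, and put $y_v=(p_v-p)(a)/\sqrt{\chi(a,a)}$ for a fixed $p\in\Pos$. This is tame by (T1).

Now let $P$ act on $T$. If $A_i$ is elliptic, choose a fixed vertex $x(i)$ equivariantly. Let $I_x$ consist of the edges at $x$ and the indices with $x(i)=x$. Let $\Lambda$ be the set of axes of the hyperbolic $A_i$. We let $\mathcal A(P,I)$ consist of the $A_\lambda$ and the members of the $\mathcal A(P_x,I_x)$, for $\lambda\in\Lambda$ and $x$ ranging over orbit representatives.

For $\lambda\in\Lambda$, let $V_\lambda$ be the union of the $V_i$ for which $A_i$ has axis $\lambda$. We write $\lambda\ni v$ if $v\in V_\lambda$. For a given $v$ there are finitely many such $\lambda$.

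Let $t_\lambda$ generate the pointwise stabilizer of $\lambda$, which may be trivial. Let $u_\lambda$ generate $\{a\in A_\lambda\mid\chi(a,t_\lambda)=0\}$. This group is infinite cyclic and hyperbolic, because $\chi$ is rational and positive definite on $A_\lambda$. We choose the $u_\lambda$ equivariantly. The elements $t_\lambda$ and $u_\lambda$ generate a finite index subgroup of $A_\lambda$. The realization will be a product of two factors, one for the $u_\lambda$ and one for the elliptic elements.

\medskip
\noindent{\em Step 1: the Euclidean factor.}
We construct an action of $P$ on a Euclidean space $\E$, with finite linear part, in which every $P_x$ acts through a finite group. A power $g^m$ of any element is then a translation, and we write $m\tau'(g)$ for its vector. We also construct an equivariant map $v\mapsto y'_v\in\E$ with
\begin{equation}\label{eucl}
\langle y'_v-y'_w,\tau'(u_\lambda)\rangle=(p_v-p_w)(u_\lambda)\qquad\text{for all }v,w\in V_\lambda.
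\end{equation}

For a finite index subgroup $N\lhd P$, let $K$ be generated by the vertex stabilizers of $N$. Then $\bar P=P/K$ acts geometrically on the tree $\bar T=K\backslash T$, and is virtually free. Edge stabilizers are closed. So for deep $N$ each $\lambda\in\Lambda$ maps isomorphically to a line $\bar\lambda$, and distinct $\lambda\ni v$ have distinct images.

We can also arrange that axes in different $P$-orbits have images in different orbits. By Lemma \ref{neat}(b), some $l$ exceeds all overlaps of distinct members of $\Lambda$. So it suffices to keep apart the finitely many orbits of oriented segments of length $l$ in these axes. Take representatives $\sigma,\sigma'$ of two such orbits with the same first edge $e$, and with last edges $e_1,e_1'$. Then $e_1'\notin P_ee_1$. By Lemma \ref{neat}(a), $e_1'\notin NP_ee_1$ for deep $N$. So the images of $\sigma$ and $\sigma'$ lie in different orbits.

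For a finite index free subgroup $\Gamma\le\bar P$ and a homomorphism $\xi:\Gamma\to\R$, consider the induced affine action on $\R^{\bar P/\Gamma}$. For $m$ sufficiently divisible, the vector $\tau'(u)$ has coordinates $\xi(g^{-1}u^mg)/m$. We use two kinds of such actions.

First, fix $v$. Suitable powers of the $u_\lambda$ with $\lambda\ni v$ are part of a basis of some $\Gamma$, by ping-pong and M.~Hall's theorem. So in a product $\E_0$ of finitely many such actions, the vectors $\tau'(u_\lambda)$ with $\lambda\ni v$ are linearly independent for every $v$.

Second, fix $\lambda_0$ and a power $u_{\lambda_0}^k$ lying in a finite index free subgroup of $\bar P$. Given $R$, Hall's theorem gives $\Gamma\ni u_{\lambda_0}^k$ such that the $R$-neighbourhood of the circle $\langle u_{\lambda_0}^k\rangle\backslash\bar\lambda_0$ in $\langle u_{\lambda_0}^k\rangle\backslash\bar T$ embeds in $\Gamma\backslash\bar T$. Let $\xi$ count signed passages through one edge $\varepsilon$ of this circle. Then $|\tau'(u_{\lambda_0})|\ge1/k$.

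Let $\lambda$ lie in another orbit. Translates of $\bar\lambda$ have bounded overlap with $\bar\lambda_0$. So their images pass $\varepsilon$ a bounded number of times in each segment of length $R$, and every coordinate of $\tau'(u_\lambda)$ is $O(1/R)$. Each edge of $\bar T$ is sent into $\Gamma\varepsilon$ by $g^{-1}$ for a bounded number of cosets $g\Gamma$. So the sum of the absolute values of the coordinates is $O(1)$. Hence $|\tau'(u_\lambda)|^2=O(1/R)$.

Squared lengths add under products. So a product $\E$ of a rescaled copy of $\E_0$ with rescaled actions of the second kind, one for each orbit in $\Lambda$, achieves $|\tau'(u_\lambda)|^2=\chi(u_\lambda,u_\lambda)$ for all $\lambda$. Since $\tau'(t_\lambda)=0$, each $a\in A_\lambda$ shifts the affine function $\langle\cdot,\tau'(u_\lambda)\rangle$ by $\chi(a,u_\lambda)$. It shifts $(p_v-p)(u_\lambda)$ by the same amount.

We may therefore equivariantly prescribe, for each $v\in V_\lambda$, a value of this affine function at $y'_v$, so that (\ref{eucl}) results. For each $v$ these finitely many linear equations are independent. Solve them on orbit representatives of $\Omega$.

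\medskip
\noindent{\em Step 2: systems for the vertex groups.}
Choose equivariantly a finite subtree $T_v\subset T$ for each $v\in\Omega$. We require that it meets every orbit of edges and contains $x(i)$ for each elliptic $i$ with $v\in V_i$. We also require that the axes $\lambda\ni v$ meet $T_v$ and leave it along pairwise disjoint rays.

Fix a large $m$ and put $H_v=\langle u_\lambda^m\mid\lambda\ni v\rangle$. We have $H_{gv}=gH_vg^{-1}$, so the sets $[v]=H_vv$ partition $\Omega$. Call the segment of $\lambda$ from $T_v$ to $T_{u_\lambda^mv}$ a {\em bridge}.

By ping-pong, for each class $\omega=[v]$ the trees $T_w$ with $w\in\omega$ are pairwise disjoint. Together with their bridges they form a tree $T_\omega$, on which $H_v$ acts freely and cocompactly. The bridges are long and have disjoint interiors, and $T_\omega$ contains every $\lambda\ni v$. Put
$$\Omega_x=\{\omega\mid x\in T_\omega\},\qquad V_e=\{\omega\mid e\subset T_\omega\},\qquad \bar V_i=\{[v]\mid v\in V_i\}.$$
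Then $\Omega_x$ is a free cofinite $P_x$-set, and $V_e$ is non-empty and $P_e$-cofinite.

We define $p^x_\omega\in\Pos$ for $\omega\in\Omega_x$. If $x\in T_v$ with $v\in\omega$, put $p_\omega^x=p_v$. Now consider the bridge from $T_v$ to $T_{v'}$, where $v'=u_\lambda^mv$.
\begin{itemize}
\item If $t_\lambda\ne1$, use $p_v$ at all interior vertices. Note that $(p_{v'}-p_v)(t_\lambda)=m\chi(u_\lambda,t_\lambda)=0$.
\item If $t_\lambda=1$, Lemma \ref{neat}(c) gives an interior vertex $x$ whose two edges $e,e'$ in the bridge satisfy $P_e\cap P_{e'}=1$. Use $p_v$ before $x$ and $p_{v'}$ after $x$. At $x$, use Lemma \ref{positions}(iii) to agree with $p_v$ on $P_e$ and with $p_{v'}$ on $P_{e'}$.
\end{itemize}
These choices can be made equivariantly, since $P$ acts freely on $\Omega$. By construction,
\begin{equation}\label{match}
p^x_\omega-p^{x'}_\omega\ \text{ vanishes on }P_e,\qquad\text{for }e=[x,x']\subset T_\omega.
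\end{equation}
Moreover $(p^x_{[v]}-p_v)(t_\lambda)=0$ whenever $x\in\lambda$ and $\lambda\ni v$.

The sets $V_e$ and $\bar V_i$, for $e,i\in I_x$, now form a system for $P_x$. By induction we choose realizations $M_x$ equivariantly. We write $d_x$ for the induced pseudo-metric on $\Omega_x$.

\medskip
\noindent{\em Step 3: matching the edge flats.}
Let $J$ be a highly divisible integer, and let $a_e\in P_e$ be the element of height $J$. We may assume that it acts by a translation on the flats of $e$ at both endpoints. For $\omega,\omega'\in V_e$ put $\Delta=(p^x_\omega-p^x_{\omega'})(a_e)$ and $c=\chi(a_e,a_e)$, and define
$$Q_e(\omega,\omega')=\frac{\Delta^2-\mathrm{dist}(\Delta,c\Z)^2}{c}.$$
By (\ref{match}), this does not depend on the endpoint $x$ of $e$.

For large $J$ we have $Q_e=Q_{e'}$ on $V_e\cap V_{e'}$, for all edges $e,e'$ at $x$. Indeed, if $P_e\cap P_{e'}\ne1$ then $a_e=a_{e'}$. Otherwise $V_e\cap V_{e'}$ is finite, because the action on $\Omega_x$ is free. There are finitely many orbits of such pairs with non-empty intersection. As $\Delta$ is proportional to $J$ and $c$ to $J^2$, both functions vanish on these intersections for large $J$.

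By (\ref{bus}), $d_x^2-\Delta^2/c$ is the squared distance orthogonal to $\tau(a_e)$. Therefore $R_e=Q_e-d_x^2$ is invariant under $\langle a_e\rangle$ in each variable separately. The functions $R_e$ are symmetric, vanish on the diagonal, and agree on overlaps.

By Lemma \ref{neat}(a) there is a finite index subgroup $N\lhd P$ with the following property. Suppose that $e,e'$ are edges at $x$, possibly equal, with $V_e\cap V_{e'}\ne\emptyset$. Then two orbits $\langle a_e\rangle\omega\subset V_e$ and $\langle a_{e'}\rangle\omega'\subset V_{e'}$ intersect as soon as their images in $N_x\backslash\Omega_x$ do, where $N_x=N\cap P_x$. There are only finitely many conditions, up to the action of $P$. This has two consequences.

First, the $R_e$ with $x\in e$ descend to a single partially defined function on $(N_x\backslash\Omega_x)^2$. To see this, take pairs in $V_e^2$ and $V_{e'}^2$ with the same image. After translating by $N_x$, they are $(\omega_0,\omega)$ and $(\omega_0,\omega')$. There is $\omega''\in\langle a_e\rangle\omega\cap\langle a_{e'}\rangle\omega'$, and
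$$R_e(\omega_0,\omega)=R_e(\omega_0,\omega'')=R_{e'}(\omega_0,\omega'')=R_{e'}(\omega_0,\omega').$$
Extend this function by $0$ to a symmetric $P_x$-invariant function $R^x$.

Second, two points of $V_e$ lie in the same $N_x$-orbit if and only if they lie in the same $(N\cap P_e)$-orbit, by freeness. This condition does not depend on the endpoint $x$.

Fix a large constant $D$, the same for all $x$. Adding $D$ to $R^x$ off the diagonal gives the squared distances of a nearly regular Euclidean simplex with vertex set $N_x\backslash\Omega_x$. The finite group $P_x/N_x$ acts on the span of this simplex. Multiply $M_x$ by this span, and use the vertices as second coordinates of the marked points. By (T2), this is again a realization.

The squared distance on $V_e$ is now $Q_e$ between points of the same $(N\cap P_e)$-orbit, and $Q_e+D$ otherwise. It is the same at both ends of $e$. So the two flats of $e$ are isometric, by a unique isometry respecting the marked points.

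\medskip
\noindent{\em Step 4: conclusion.}
Glue the $M_x$ along these isometries to obtain $M'$. Since $T_\omega$ is connected, each class $\omega$ determines a single point $y_\omega\in M'$. Let $\bar E_i$ be the closed convex hull of the points $y_\omega$ with $\omega\in\bar V_i$. If $A_i$ has axis $\lambda$, then $\bar V_i\subset V_e$ for all $e\subset\lambda$. So $(M',(\bar E_i))$ is tame by Proposition \ref{gluing}.

Put $M=M'\times\E$ and $y_v=(y_{[v]},y'_v)$. The hull $E_i$ is a flat in $\bar E_i\times\E$, and $M$ is tame by (T2). It remains to check (\ref{bus}).

If $i$ is elliptic, a power of the generator of $A_i$ acts trivially on $\E$. Then (\ref{bus}) holds by induction, because $p^{x(i)}_{[v]}=p_v$ for $v\in V_i$.

If $A_i$ has axis $\lambda$, take a non-trivial $a=t_\lambda^ju_\lambda^{ml}\in A_i$ with $j$ and $l$ highly divisible. The element $u_\lambda^m$ fixes $\bar E_i$ pointwise, and $t_\lambda^j$ acts trivially on $\E$. So $a$ acts on $E_i$ as the translation by $(\tau(t_\lambda^j),ml\,\tau'(u_\lambda))$, where the first vector is taken in the flat of an edge of $\lambda$. By induction, Step 2 and (\ref{eucl}), the inner product of this vector with $y_v-y_w$ is
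$$(p_v-p_w)(t_\lambda^j)+(p_v-p_w)(u_\lambda^{ml})=(p_v-p_w)(a).\qedhere$$
\end{proof}

We write $|g|_X$ for the translation length of $g$ on $X$. We now recall how actions give forms. Let a group act by semisimple isometries on a complete CAT(0) space $Z$. The minimal set of a hyperbolic element $g$ splits off a line, on which the centralizer of $g$ acts by translations \cite[II.6.8]{BHa}. Let $\chi_Z(g,g')$ be $|g|_Z$ times the signed translation of $g'$ on this line, and put $\chi_Z(g,\cdot)=0$ if $g$ is elliptic. By \cite[II.7.20]{BHa}, this is the inner product of the translation vectors of $g$ and $g'$ in a common invariant Euclidean subspace. So $\chi_Z$ is a form, with $\chi_Z(g,g)=|g|_Z^2$.

\begin{corollary}\label{prescribe}
Let $P$ be a neat polynomial torus which is a CAT(0) group. Let $\chi$ be a real form on $P$ that is positive definite on all abelian subgroups, and let $a_1,\ldots,a_k$ be vertical elements. Then $P$ acts geometrically on a CAT(0) space $X$ with $|a_j|_X^2=\chi(a_j,a_j)$ for all $j$.
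\end{corollary}

\begin{proof}
Put $I=\coprod_jP/\langle a_j\rangle$, and let $\mathcal A$ consist of $\mathcal A(P,I)$ and the $\langle a_j\rangle$. Let $P$ act geometrically on $Z$. Rescale $Z$ so that $\chi-\chi_Z$ is positive definite on the members of $\mathcal A$.

The restrictions of forms to $\mathcal A$ make up a finite dimensional vector space. It is spanned by the restrictions of rational forms, because composing a form with a $\Q$-linear map $\R\to\Q$ gives a form. Positive definiteness is an open condition. So on $\mathcal A$ we can write $\chi-\chi_Z=\sum_lc_l\chi_l$, where $c_l>0$ and the $\chi_l$ are rational forms, positive definite on $\mathcal A$.

Apply Proposition \ref{realize} to $\chi_1$ and any system with index set $I$, for example $\Omega=\coprod_jP$ with the cosets as the sets $V_i$. Rescale the realization by $\sqrt{c_1}$, and solve the task over $Z$ in which the $Y_i$ are axes. These axes embed isometrically in the solution $Z_1$, so
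$$|a_j|^2_{Z_1}=|a_j|_Z^2+c_1\chi_1(a_j,a_j).$$
Repeat with $Z_1$ and $\chi_2$, and so on.
\end{proof}

\section{Proof of the main theorem}

We use the following standard observation. Let a finite index subgroup of a torsion-free group $G$ act freely by semisimple isometries on a complete CAT(0) space. Then so does $G$, by the induced action on a finite power of that space. Indeed, an isometry with a hyperbolic power is hyperbolic \cite[II.6.8]{BHa}. Properness of the space and of the action are preserved.

\begin{proof}[Proof of Proposition \ref{poly}]
Let $\chi$ be a Euclidean structure on the polynomial torus $P$. On an abelian subgroup, $\chi$ is positive semidefinite and its kernel contains no non-zero rational vector. After adding the form $h(g)h(g')$, we may therefore assume that $\chi$ is positive definite on all abelian subgroups.

Suppose first that $P$ is neat, and use induction on the rank. The case $P\cong\Z$ is clear. Otherwise $P$ acts on $T$, and the vertex groups are CAT(0). By Corollary \ref{prescribe}, each $P_x$ acts geometrically on a CAT(0) space in which the generator $a$ of each incident edge group has translation length $\sqrt{\chi(a,a)}$.

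The quotients are compact non-positively curved spaces. Since $\chi$ is invariant under conjugation, the two closed geodesics associated with each edge of $P\backslash T$ have the same length. Joining them by flat cylinders gives a compact non-positively curved space with fundamental group $P$, by \cite[II.11.13]{BHa}.

In general, $P$ has a neat subgroup of finite index, which is CAT(0) by the above. So $P$ acts properly by semisimple isometries on a proper CAT(0) space, and Corollary \ref{proper} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A geometric action of a torsion-free group is free and semisimple, so (1) implies (2). For an action on $Z$ as in (2), the form $\chi_Z$ is a Euclidean structure, which gives (3). Restriction gives (4), and Proposition \ref{poly} gives (5). Finally, $G_\alpha$ is hyperbolic relative to the one-ended groups in $\mathcal H_\alpha$ by \cite{GL}, and it has special fillings by Proposition \ref{Gsf}. So (5) implies (1) by Theorem \ref{comb}.
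\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A torsion-free subgroup of a CAT(0) group acts freely by semisimple isometries on a complete CAT(0) space. By the observation above, $G_\alpha$ satisfies condition (2) of Theorem \ref{main}. This proves the first assertion, and with it (a) and (b). In case (c), each group in $\mathcal H_\alpha$ is virtually $H_i\times\Z$. So it is CAT(0) by the first assertion, and condition (5) holds.
\end{proof}

\end{document}
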